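\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb}
\allowdisplaybreaks

\let\pa\partial
\let\eps\varepsilon
\let\vr\varrho
\newcommand{\R}{{\mathbb R}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\logit}{\operatorname{logit}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Single-file ion transport]{Hydrodynamic limit, current blockade, and
bistability for single-file ion transport}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The lattice model behind the Poisson-Nernst-Planck equations with size exclusion
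is analyzed, without any closure assumption, in a single-file channel between two
reservoirs. The number of species, the diffusivities, the valences, the permanent
charge, and the voltage are arbitrary. With exponentially high probability, the
concentrations follow not the mean-field cross-diffusion system but a
hyperbolic-parabolic system with an inflow condition, whose weak solutions are
unique for regular initial data. The reversal potential splits into two explicit
thresholds. Between them, the channel is either blocked or has two stable states
with opposite currents and exponentially long lifetimes. Open and closed metastable
states may coexist. For uncharged particles, the first-order phase transition
predicted by Brzank and Sch\"utz is proved. The main difficulty is that the dynamics
preserves the order of the ions. The composition of the inflow is identified by a
localized entropy inequality for the sequence of ion types.
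\end{abstract}

\keywords{Ion transport, single-file diffusion, exclusion process, hydrodynamic
limit, entropy method, uniqueness of weak solutions, metastability.}

\subjclass[2020]{60K35, 82C22, 35K65, 35Q92.}

\maketitle

\section{Introduction}

Many biological channels and nanopores are so narrow that ions cannot pass each
other \cite{HoKe55}. Burger, Schlake, and Wolfram \cite{BSW12} included the finite
ion size in the Poisson-Nernst-Planck equations by starting from a lattice with at
most one ion per site and neglecting all correlations. The resulting
cross-diffusion system was analyzed by Gerstenmayer and J\"ungel \cite{GeJu18}.
In this paper, we go back to the stochastic lattice model in the single-file
geometry. We determine its true macroscopic limit, show that the limit problem is
well posed, and find the voltages at which the channel conducts.

\subsection{Model equations}

A configuration is a vector $\eta\in\{0,\ldots,n\}^N$, where $\eta_j=i\ge1$ if site
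$j$ carries an ion of the $i$th species and $\eta_j=0$ if it is vacant. Let
$\eta_j^i$ be the indicator of $\{\eta_j=i\}$, and define the concentrations by
$u_i^N(x)=\eta_j^i$ for $(j-1)/N<x\le j/N$. For any vector $u=(u_1,\ldots,u_n)$, we
write $\vr=\sum_{i=1}^nu_i$ and $u_0=1-\vr$. The reservoirs have fixed
concentrations $u^L$, $u^R$ and compositions $\theta^L=u^L/\vr^L$,
$\theta^R=u^R/\vr^R$. They are represented by setting $\eta_0^i=u_i^L$ and
$\eta_{N+1}^i=u_i^R$ for $i=0,\ldots,n$.

A profile $u$ generates the electric potential $\Phi$ through
\begin{equation}\label{1.poi}
  -\lambda^2\pa_x^2\Phi=\sum_{i=1}^nz_iu_i+f\quad\mbox{in }(0,1),\qquad
  \Phi(0)=V,\quad\Phi(1)=0,
\end{equation}
and the $i$th species feels the potential $F_i=\beta z_i\Phi+W_i$. Here, $z_i$ is
the valence, $f$ the permanent charge, $\lambda^2$ the permittivity, $V$ the
voltage, $\beta$ the inverse thermal voltage, and $W_i$ an external potential.
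For $j=0,\ldots,N$, bond $j$ joins the sites $j$ and $j+1$. An ion of type $i$
crosses it to the right and to the left with the respective rates
\begin{equation}\label{1.rates}
  N^2D_i\,\eta_j^i\eta_{j+1}^0\,e^{-\pa_xF_i(j/N)/(2N)},\qquad
  N^2D_i\,\eta_j^0\eta_{j+1}^i\,e^{\pa_xF_i(j/N)/(2N)},
\end{equation}
where $F_i$ is computed from $u^N$. This defines an irreducible Markov chain. We
denote its law by $\PP$ and its invariant measure by $\pi_N$.

Factorizing all expectations leads to the system of \cite{BSW12,GeJu18},
\begin{equation}\label{1.mf}
  \pa_tu_i=D_i\pa_x\big(u_0\pa_xu_i-u_i\pa_xu_0+u_0u_i\pa_xF_i\big).
\end{equation}
We show that the limit $N\to\infty$ is governed instead by
\begin{equation}\label{1.eq}
  \pa_tu_i=\pa_x\bigg(\frac{u_i}{\sum_{k=1}^nu_k/D_k}
  \Big(\pa_x\vr+u_0\sum_{k=1}^nu_k\pa_xF_k\Big)\bigg),\quad i=1,\ldots,n.
\end{equation}
All species move with the same velocity, and the diffusion matrix has rank one.
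The Dirichlet problem is therefore overdetermined. The correct boundary conditions
are
\begin{equation}\label{1.bc}
  \vr=\vr^{L,R}\ \mbox{at all times},\qquad
  u/\vr=\theta^{L,R}\ \mbox{when ions flow in}.
\end{equation}
The direction of the flow is part of the unknown and may change in time.

For two uncharged species, the chain \eqref{1.rates} is the model of Brzank and
Sch\"utz \cite{BrSc06,BrSc07}. They obtained a regularized form of \eqref{1.eq}
from a heuristic ansatz. They also predicted, and confirmed by simulations, a
discontinuous phase transition of the steady state. Rigorous results are known for
colored particles with equal rates and without reservoirs \cite{Qua92}, for a
tagged particle in an infinite file with particle-dependent rates \cite{GoJa08},
and for one species between reservoirs \cite{ELS91}. Models in which different ions
may swap places lead to uniformly parabolic limits; see \cite{CGNSV26} and the
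references therein. We know of no previous derivation of
\eqref{1.eq}-\eqref{1.bc} for unequal diffusivities or valences.

\subsection{Key idea of the analysis}

We work with the height function $M^N=(M_1^N,\ldots,M_n^N)$, where
\begin{equation}\label{1.M}
  M_i^N(x,t)=\int_0^xu_i^N(x',t)dx'
  -\frac1N\big(\mbox{net inflow of type $i$ through bond $0$ up to time }t\big).
\end{equation}
A jump across bond $j$ changes $M_i^N(j/N,t)$ by $\mp1/N$. Let $|\cdot|$ be the
$\ell^1$ norm on $\R^n$. For any function $M$ with $\pa_xM_i\ge0$, we set
$$
  m=\sum_{i=1}^nM_i,\quad a(t)=m(0,t),\quad b(t)=m(1,t),\quad
  \Theta(m(x,t),t)=M(x,t).
$$
Since $|M(x,t)-M(x',t)|=|m(x,t)-m(x',t)|$, the function $\Theta(y,t)$ is well
defined for $a(t)\le y\le b(t)$ and depends continuously on $M$. The level $y$ is a
Lagrangian label of the ions, and $\theta=\pa_y\Theta$ is their composition. Such
coordinates are classical for populations with a common velocity \cite{BGHP85}.

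As observed in \cite{BrSc07}, the sum of the microscopic currents with the weights
$1/D_i$ is a discrete gradient, up to the drift. This gives one equation. The
other bulk equations say that $\Theta(y,t)$ does not depend on $t$ while the level
$y$ is inside the channel.

The difficult part is the inflow condition. Ions enter and leave at a rate of order
$N^2$, and only a fraction of order $1/N$ stays. Ions of type $i$ enter at a rate
proportional to $D_iu_i^L$, not to $u_i^L$, and their chance to stay depends on
$D_i$. Local equilibrium describes the first few ions, but not the frozen sequence
of types behind them. We consider this sequence as a random word and estimate its
entropy relative to independent letters with law $\theta^L$. By reversibility,
jumps near the reservoir do not increase this entropy, provided that the occupation
of the nearby sites is included. The entropy flux from the rest of the channel is
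$o(N)$ after averaging over a suitable dyadic range of cuts. A biased word would
have an entropy of order $N$, so it cannot be built.

\subsection{Main results}

We prove (i) the hydrodynamic limit, (ii) the uniqueness of weak solutions, and
(iii) results on the large-time behavior of both the limit problem and the Markov
chain. Let $\DD=\{u\in(0,1)^n:\vr<1\}$. Our assumptions are as follows.

\begin{itemize}
\item[(A1)] Parameters: $n\ge1$, $D_i,\beta,\lambda>0$, and $z_i,V\in\R$.
\item[(A2)] Given functions: $f\in L^\infty(0,1)$, $W_i\in C^1([0,1])$, and
$W_i(0)=W_i(1)=0$.
\item[(A3)] Reservoirs: $u^L,u^R\in\DD$.
\item[(A4)] Initial data (for uniqueness only): $u^0\in BV(0,1;\overline\DD)$, and
$\vr^0$ is Lipschitz continuous and positive with $\vr^0(0)=\vr^L$,
$\vr^0(1)=\vr^R$.
\end{itemize}

A {\em weak solution} to \eqref{1.poi}, \eqref{1.eq}, \eqref{1.bc} on $[0,T]$ is a
function $M\in(C^0\cap H^1)([0,1]\times[0,T];\R^n)$ with $M(0,0)=0$ and
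$u=\pa_xM\in\overline\DD$ that has the following properties.

\begin{itemize}
\item[(S1)] $\vr\in L^2(0,T;H^1(0,1))$, $\vr(0,\cdot)=\vr^L$, $\vr(1,\cdot)=\vr^R$,
and
$$
  \sum_{i=1}^n\frac{\pa_tM_i}{D_i}=\pa_x\vr+u_0\sum_{i=1}^nu_i\pa_xF_i.
$$
\item[(S2)] If $a<y<b$ on $[s,t]$, then $\Theta(y,s)=\Theta(y,t)$.
\item[(S3)] Let $s<t$ and $a<y<b$ on $(s,t]$. If $y=a(s)$, then
$\Theta(y,t)-M(0,t)=(y-a(t))\theta^L$. If $y=b(s)$, then
$M(1,t)-\Theta(y,t)=(b(t)-y)\theta^R$.
\end{itemize}

In the two cases of (S3), we say that the level $y$ has entered from the left or
from the right. Lemma \ref{lem.struct} shows that weak solutions satisfy
\eqref{1.eq}. Let $\cS_T$ be the set of weak solutions, with the uniform distance,
and let $\cS_T(u^0)$ be the subset with initial datum $u^0$. The distance
$d(u,v)=\sup_x|\int_0^x(u-v)dx'|$ metrizes the weak convergence of profiles.

\begin{theorem}[Hydrodynamic limit]\label{thm.hydro}
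Let (A1)-(A3) hold and let $T,\eps>0$. Then $\cS_T$ is compact, and there exists
$c>0$ such that for all large $N$ and every initial configuration,
\begin{equation}\label{1.hydro}
  \PP\big(\dist(M^N,\cS_T)\ge\eps\big)\le e^{-cN}.
\end{equation}
For every measurable $u^0:(0,1)\to\overline\DD$, there exists a global weak
solution. If $d(u^N(0),u^0)\to0$, then \eqref{1.hydro} holds with $\cS_T(u^0)$ in
place of $\cS_T$.
\end{theorem}

The proof uses the entropy method of Guo, Papanicolaou, and Varadhan
\cite{GPV88,KiLa99}, applied to the chain conditioned on a rare event. The idea of
following the entropy of marginals across a cut is taken from Fritz \cite{Fri90}.
Its use for the word of ion types (Lemma \ref{lem.word}) is the main new step.

\begin{theorem}[Uniqueness of weak solutions]\label{thm.unique}
Let (A1)-(A4) hold. Then $\cS_T(u^0)$ consists of a single solution $M$, and
$\pa_tM$ is bounded.
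\end{theorem}

No relation between the diffusivities or the valences is needed. The function $m$
solves a scalar parabolic equation with discontinuous coefficients, which depend on
the history of its boundary values. We first bound the flux. Then we compare two
solutions by means of a barrier built from the variation of the composition.

Next, we turn to the current. Let $Q(t)=\int_0^1(M(x,0)-M(x,t))dx\in\R^n$ be the
amount transported to the right, and define $Q^N$ in the same way. The scaled
stationary flux of the chain is $J^N=\EE_{\pi_N}Q^N(1)$. A weak solution is
{\em stationary} with flux $J\in\R^n$ if $\pa_tM=-J$. With
$\logit s=\log(s/(1-s))$, we introduce the two affinities
$$
  A^{L}=\logit\vr^L-\logit\vr^R+\beta V\bar z^L,\qquad
  A^{R}=\logit\vr^L-\logit\vr^R+\beta V\bar z^R,
$$
where $\bar z^{L,R}=\sum_{i=1}^nz_i\theta_i^{L,R}$ are the mean valences of the
reservoirs.

\begin{theorem}[Conduction thresholds]\label{thm.cond}
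Let (A1)-(A3) hold.

{\rm(i)} A stationary solution with $\sum_iJ_i>0$ exists if and only if $A^L>0$.
It is unique and has the composition $\theta^L$. A stationary solution with
$\sum_iJ_i<0$ exists if and only if $A^R<0$. It is unique and has the composition
$\theta^R$. All other stationary solutions have $J=0$.

{\rm(ii)} Let $(u^*,J^*)$ be one of these conducting states. There exist
$\delta,c,C>0$ such that every weak solution with $d(u(0),u^*)\le\delta$ satisfies
$d(u(t),u^*)\le Ce^{-ct}$. Moreover, for every $\eps>0$ there exist $\delta,c>0$
such that, if $N$ is large and $d(u^N(0),u^*)\le\delta$, then with probability at
least $1-e^{-cN}$,
$$
  d(u^N(t),u^*)+|Q^N(t+1)-Q^N(t)-J^*|\le\eps\quad\mbox{for all }t\le e^{cN}.
$$

{\rm(iii)} If $A^L\le0\le A^R$, then $J^N\to0$, and all weak solutions satisfy
$\int_0^\infty\!\int_0^1|\pa_tM|^2dxdt\le C$. If $A^L<0<A^R$, then also
$\sup_{t>0}|Q(t)|\le C$.
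\end{theorem}

\begin{remark}\rm
1.~The thresholds do not depend on $D_i$, $\lambda$, $f$, or $W_i$. For instance,
let $\bar z^L>\bar z^R>0$ and $\vr^L\ne\vr^R$. Then $A^L$ and $A^R$ vanish at two
different voltages. Between them, the channel is blocked if $\vr^L>\vr^R$, and it
has two stable states with opposite currents if $\vr^L<\vr^R$.

2.~Both effects are absent from \eqref{1.mf}. For a steady state of \eqref{1.mf}
with values in $\DD$, the flux of the $i$th species has the sign of
$\log(u_i^L/u_0^L)-\log(u_i^R/u_0^R)+\beta z_iV$. Its direction is thus fixed by the
data, and all fluxes vanish only in thermal equilibrium.
\qed
\end{remark}

It has been asked whether gating can arise from noise-induced transitions between
steady states of a model with finite ion size \cite{GLE18}. The next result, combined
with Theorem \ref{thm.cond}(ii), shows that an open and a closed state with
exponentially long lifetimes can coexist in the irreducible chain \eqref{1.rates}.

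\begin{theorem}[Closed states]\label{thm.closed}
Let $n\ge2$, and let all data in (A1)-(A3) except $W_i$ be given. There exist
potentials $W_i$ satisfying (A2), a constant $c>0$, and, for all large $N$, initial
configurations such that with probability at least $1-e^{-cN}$, no ion passes from
one reservoir to the other before time $e^{cN}$.
\end{theorem}

The last result is the phase transition predicted in \cite{BrSc06,BrSc07}, for any
number of species.

\begin{theorem}[Boundary-induced phase transition]\label{thm.phase}
Let (A1)-(A3) hold with $z_i=0$, $W_i=0$, and $\vr^L>\vr^R$. Set
$$
  u^*(x)=\big(\vr^L+(\vr^R-\vr^L)x\big)\theta^L,\qquad
  J^*=\frac{\vr^L-\vr^R}{\sum_{k=1}^n\theta_k^L/D_k}\,\theta^L.
$$
Then $J^N\to J^*$, and for every $\eps>0$ there exists $c>0$ such that
$\pi_N(d(u^N,u^*)\ge\eps)\le e^{-cN}$ for large $N$. If $\vr^L<\vr^R$, the same
holds with $\theta^R$ in place of $\theta^L$.
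\end{theorem}

\begin{remark}\rm
1.~If $\theta^L\neq\theta^R$, the composition of the whole channel jumps at
$\vr^L=\vr^R$. On this line, $J^N\to0$ by Theorem \ref{thm.cond}(iii), but we do not
identify the stationary composition.

2.~We do not know whether uniqueness holds without (A4). Theorems \ref{thm.hydro},
\ref{thm.cond}, \ref{thm.closed}, and \ref{thm.phase} do not assume it.
\qed
\end{remark}

Section \ref{sec.hydro} contains the proof of the hydrodynamic limit and Section
\ref{sec.unique} the proof of uniqueness. Theorems \ref{thm.cond},
\ref{thm.closed}, and \ref{thm.phase} are proved in Section \ref{sec.time}. A
pointwise estimate for linear equations is deferred to the Appendix.

\section{Hydrodynamic limit}\label{sec.hydro}

Let $\Phi^D$ solve \eqref{1.poi} with $u=0$. Then
\begin{equation}\label{2.Phi}
  \pa_x\Phi=\pa_x\Phi^D-\lambda^{-2}\sum_{i=1}^nz_i\Big(M_i-\int_0^1M_idx\Big).
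\end{equation}
Hence, the functions $\pa_xF_i$ are uniformly bounded, equicontinuous in $x$, and
Lipschitz continuous with respect to $M$ in the uniform norm. We write
$\zeta_j=1-\eta_j^0$ for the occupation numbers. The function
$\varphi(q|\kappa)=q\log(q/\kappa)-q+\kappa$ is jointly convex and homogeneous of
degree one. For $\xi\in\R$ and $\Lambda>0$, it satisfies
\begin{equation}\label{2.fenchel}
  (\sqrt q-\sqrt\kappa)^2\le\varphi(q|\kappa),\qquad
  q\xi\le\Lambda\varphi(q|\kappa)+\Lambda\kappa(e^{\xi/\Lambda}-1).
\end{equation}
We often use the fact that the Hellinger distance $\sum(\sqrt p-\sqrt{p'})^2$ does
not increase when passing to marginals. In this section, $C$ depends only on $T$
and on the data in (A1)-(A3).

\medskip
{\em Step 1: Entropy production.} Fix an initial configuration and an event $\cB$,
depending on the path up to time $T$, with $\PP(\cB)\ge e^{-h}$ and $h\le N$. Let
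$\QQ=\PP(\,\cdot\,|\cB)$, with expectation $\EE$. Let $c$ be the rates
\eqref{1.rates}, $c^0$ the same rates with $F_i=0$, and $\hat c$ the predictable
jump intensities under $\QQ$. By Girsanov's formula \cite{Leo12},
$\EE\int_0^T\sum\varphi(\hat c|c)dt$ is the relative entropy of $\QQ$ with respect
to $\PP$, which is at most $h$. Moreover, \eqref{2.fenchel} with
$\xi=\log(c/c^0)=O(1/N)$ gives
\begin{equation}\label{2.cost}
  \varphi(\hat c|c^0)\le2\varphi(\hat c|c)+c(e^\xi-2+e^{-\xi})
  \le2\varphi(\hat c|c)+C.
\end{equation}

We consider the process $X=\eta$ on its state space $\mathcal X$. In Step 4, we
also need $X=(\eta,k)$ on a subinterval of $[0,T]$. There, the counter $k$ increases
or decreases by one when an ion enters or leaves through bond $0$, and $X$ stays
$\QQ$-a.s.\ in a given set $\mathcal X\subset\{0,\ldots,n\}^N\times\{0,\ldots,N\}$.
In both cases, let $\mu_t$ be the law of $X_t$ under $\QQ$, and let $q_t(X,X')$ be
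the mean rate of jumps from $X$ to $X'$. Then
$\pa_t\mu(X)=\sum_{X'}(q(X',X)-q(X,X'))$.

To have $\mu>0$, we multiply $\mu$ and $q$ by $1-N^{-3}$ and add $N^{-3}$ times the
uniform law on $\mathcal X$ to $\mu$. The equation for $\mu$ remains valid. The
expectation of a function $Z(X)$ changes by $O(N^{-3}\sup|Z|)$, which is negligible
everywhere below. Set $\kappa(X,X')=\mu(X)c^0(X,X')$ and $\kappa'(X,X')=\kappa(X',X)$,
and define
$$
  \cC_j=\sum\varphi(q|\kappa),\qquad\cE_j=\sum(\sqrt\kappa-\sqrt{\kappa'})^2,
  \qquad e_j=\cC_j+\cE_j.
$$
The sums run over the ordered pairs in $\mathcal X$ that are related by a jump
across bond $j$.

\begin{lemma}[A priori estimates]\label{lem.est}
For $1\le K\le N$, it holds that
\begin{equation}\label{2.est}
  \int\sum_{j=0}^K\cC_j\,dt\le2h+CK,\qquad\int\sum_{j=0}^Ne_j\,dt\le CN.
\end{equation}
\end{lemma}

\begin{proof}
The first bound follows from \eqref{2.cost} and Jensen's inequality, since the
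modification of $(\mu,q)$ increases $\cC_j$ by at most $C/N$. Let $\nu$ be the
product measure with the concentrations $u^L+(u^R-u^L)j/(N+1)$ at site $j$. Then
$\nu(\eta)c^0(\eta,\eta')=e^\sigma\nu(\eta')c^0(\eta',\eta)$, where $\sigma$ is
antisymmetric and $|\sigma|\le C/N$. By \eqref{2.fenchel} with $\Lambda=2$ and
symmetrization,
\begin{align*}
  \frac{d}{dt}\sum\mu\log\frac\mu\nu
  &=\sum q\log\frac{e^\sigma\kappa'}{\kappa}
  \le2\sum_j\cC_j+\sum\Big(2\sqrt{\kappa\kappa'}\cosh\frac\sigma2-\kappa-\kappa'\Big)\\
  &\le2\sum_j\cC_j-\sum_j\cE_j+CN,
\end{align*}
where we used $\sum\kappa\le CN^3$. Since $|\sum\mu\log(\mu/\nu)|\le CN$, the second
bound follows.
\end{proof}

{\em Step 2: Tightness.} Let $q_{ij}$ be the mean net flux of type $i$ across bond
$j$. We write $q-q'=(\sqrt q-\sqrt{q'})(\sqrt q+\sqrt{q'})$ and apply the
Cauchy-Schwarz inequality and \eqref{2.fenchel}. This gives
$|q_{ij}|\le C(N\sqrt{e_j}+e_j)$. For a fixed piecewise continuous function $\phi$,
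let
$$
  Z_\phi=\frac1N\sum_{j}\int_0^T\phi(j/N,t)\,dM_i^N(j/N,t).
$$
By \eqref{2.est},
$$
  |\EE Z_\phi|\le C\bigg(\frac1N\sum_j\int_0^T\phi(j/N,t)^2dt\bigg)^{1/2}
  +\frac CN\sup|\phi|=:C_\phi.
$$
This holds for every conditioning event of probability at least $e^{-N}$. Choosing
$\cB=\{\pm Z_\phi>C_\phi\}$, we conclude that
\begin{equation}\label{2.Z}
  \PP(|Z_\phi|>C_\phi)\le2e^{-N}.
\end{equation}

Fix $\tau\in(0,1)$. We apply \eqref{2.Z} to the indicators of the rectangles
$I\times(s,t]$, where $I$ belongs to a finite cover of $[0,1]$ by intervals of length
$\tau^{1/3}$, $s,t\in N^{-3}\mathbb Z$, and $t-s\le2\tau$. There are polynomially many
such rectangles. The number of jumps in a time interval of length $N^{-3}$ is
dominated by a Poisson variable with bounded mean. Since $|\pa_xM^N|\le1$, we obtain
for large $N$
\begin{equation}\label{2.tight}
  \PP\Big(\sup_{x,\,|t-s|\le\tau}|M^N(x,t)-M^N(x,s)|>C\tau^{1/3}\Big)\le e^{-N/2}.
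\end{equation}

\medskip
{\em Step 3: Block estimates.} Let $X=\eta$. We denote by $\bar\zeta_B$ and
$\bar\eta^i_B$ the averages over an interval $B$ of sites.

\begin{lemma}\label{lem.block}
Let $B$, $B'$ be intervals of at least $\ell$ sites, contained in an interval
$I\subset\{0,\ldots,N\}$. Let $Z=\bar\zeta_B-\bar\zeta_{B'}$ or, if $0\in I$, let
$Z=\bar\zeta_B-\vr^L$. Then
\begin{equation}\label{2.two}
  \EE Z^2\le\frac C\ell+\frac{C|I|}{N^2}\sum_{j\in I}\cE_j.
\end{equation}
If $|B|=\ell$, then
\begin{equation}\label{2.one}
  \EE\bigg|\frac1\ell\sum_{j,j+1\in B}\eta_j^i\eta_{j+1}^0
  -\bar\eta_B^i(1-\bar\zeta_B)\bigg|
  \le\frac1{\sqrt\ell}+\frac{C_\ell}{N}\Big(\sum_{j\in B}\cE_j\Big)^{1/2}.
\end{equation}
The mirror images of these estimates also hold.
\end{lemma}

\begin{proof}
In this proof, let $\zeta_0$ be an independent Bernoulli variable with mean $\vr^L$.
Let $p$ be the law of $(\zeta_0,\ldots,\zeta_N)$, and let $\tau_{jj'}$ exchange two
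coordinates. Passing to marginals gives
$\|\sqrt p-\sqrt{p\circ\tau_{j,j+1}}\|_2^2\le CN^{-2}\cE_j$ for $0\le j<N$. For
$j,j'\in I$, the map $\tau_{jj'}$ is a product of at most $2|I|$ neighboring
exchanges, each used at most twice. Hence,
$$
  \|\sqrt p-\sqrt{p\circ\tau_{jj'}}\|_2^2\le CN^{-2}|I|\sum_{l\in I}\cE_l=:\delta^2.
$$
Now, $\EE Z^2$ is an average of terms $\EE(\zeta_j-\zeta_{j'})Z$ with $j\in B$ and
$j'\in B'$ or $j'=0$. The function $Z^s=(Z+Z\circ\tau_{jj'})/2$ differs from $Z$ by
at most $1/\ell$, and
$$
  \EE(\zeta_j-\zeta_{j'})Z^s=\frac12\sum(p-p\circ\tau_{jj'})(\zeta_j-\zeta_{j'})Z^s
  \le\delta\big(\EE(Z^s)^2\big)^{1/2}.
$$
This yields \eqref{2.two}.

The jumps inside $B$ connect all placements of a given sequence of ions in $B$. By
the Poincar\'e inequality on these finite graphs, the law of $\eta|_B$ is close to a
mixture of uniform placements. The error in total variation is bounded by the last
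term in \eqref{2.one}. If $k$ ions are placed uniformly, each of them is followed by
a vacant site of $B$ with probability $1-k/\ell$. Any two of these events are
negatively correlated, since both fail with probability $k(k-1)/(\ell(\ell-1))$.
Thus, the expression in \eqref{2.one} has mean zero and variance at most $1/\ell$
under a uniform placement.
\end{proof}

{\em Step 4: Composition of the inflow.} Set $C_0=\max_i|\log\theta_i^L|$.

\begin{lemma}[Inflow condition]\label{lem.word}
Let $0\le s<t\le T$, $y\in\R$, $1\le i\le n$, and $\eps,\delta,\gamma>0$ with
$\gamma^2>C_0\delta$. Let $\cB_N$ be the event that $a^N+\eps<y<b^N-\eps$ on $[s,t]$,
that $y-a^N(s)<\delta$, and that
$$
  \big|\Theta_i^N(y,t)-M_i^N(0,t)-(y-a^N(t))\theta_i^L\big|>\gamma.
$$
Then $\limsup_{N\to\infty}N^{-1}\log\PP(\cB_N)<0$ for every sequence of initial
configurations.
\end{lemma}

\begin{proof}
Otherwise, $\PP(\cB_N)\ge e^{-h}$ with $h=o(N)$ along a subsequence. We condition on
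$\cB_N$ and set $k=\lfloor Ny\rfloor-Na^N$. On $[s,t]$, the process $X=(\eta,k)$
stays in
$$
  \mathcal X=\Big\{(\eta,k):\ \eps N/2\le k\le\sum_{j=1}^N\zeta_j\Big\}.
$$
Let $\omega=(\omega_1,\ldots,\omega_k)$ be the word formed by the types of the first
$k$ ions. For $0\le j<\eps N/2-1$, let $G_j$ be the density of the law of
$(\omega,\zeta_1,\ldots,\zeta_j)$ with respect to the measure
$$
  \nu_j(\omega,\zeta_1,\ldots,\zeta_j)=\prod_{l=1}^k\theta^L_{\omega_l}
  \prod_{l=1}^j(\vr^L)^{\zeta_l}(1-\vr^L)^{1-\zeta_l}.
$$
This measure has mass one for each word length. Set $H_j=\EE\log G_j$. The increment
$H_j-H_{j-1}$ is a conditional relative entropy and hence nonnegative.

At time $s$, we have $H_j\le-\EE\log\nu_j\le C_0\delta N+Cj+o(N)$. At time $t$, the
word lies, with probability at least $1-N^{-3}$, in a set of $\nu_0$-measure at most
$2(N+1)e^{-\gamma^2N}$, by Hoeffding's inequality. The log-sum inequality then gives
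$H_j\ge H_0\ge\gamma^2N-o(N)$. Therefore,
\begin{equation}\label{2.growth}
  H_j(t)-H_j(s)\ge(\gamma^2-C_0\delta)N-Cj-o(N).
\end{equation}
We show that the dynamics does not allow this growth.

The time derivative of $H_j$ equals $\sum q\log(G_j'/G_j)$, where $G_j'$ is the value
after the jump. Bonds $l>j$ do not contribute. For bonds $l<j$, the rates $c^0$ and
the constraint of staying in $\mathcal X$ depend only on
$(\omega,\zeta_1,\ldots,\zeta_j)$, because the types of all ions concerned can be read
from $\omega$. These rates are reversible for $\nu_j$. At bond $0$, this is the
identity $\theta_i^L\vr^L/(1-\vr^L)=D_iu_i^L/(D_iu_0^L)$. Thus,
$$
  \sum\kappa\Big(\sqrt{G_j'/G_j}-1\Big)
  =-\frac12\sum\nu_jc^0\Big(\sqrt{G_j'}-\sqrt{G_j}\Big)^2\le0,
$$
and by \eqref{2.fenchel}, bond $l$ contributes at most $2\cC_l$.

It remains to consider bond $j$. We condition on
$(\omega,\zeta_1,\ldots,\zeta_{j-1})$. This determines the type, and hence the
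diffusivity $D$, of the only ion that can cross this bond in either direction. Let
$p_{10}$, $p_{01}$ be the conditional probabilities of
$(\zeta_j,\zeta_{j+1})=(1,0)$, $(0,1)$, and let $p_1$, $p_0$ be those of
$\zeta_j=1$, $0$. Either $p_{10}=p_{01}=0$, and there is no contribution, or all four
numbers are positive. A jump to the right changes $\log G_j$ by
$\xi=\log(p_0\vr^L/(p_1(1-\vr^L)))$. By \eqref{2.fenchel}, the contribution of bond
$j$ is at most $\Lambda\cC_j+\Lambda N^2\EE(DS)$ for any $\Lambda\ge1$, where
\begin{align*}
  S&=p_{10}(e^{\xi/\Lambda}-1)+p_{01}(e^{-\xi/\Lambda}-1)\\
  &=\big(\sqrt{p_{10}}\,e^{\xi/(2\Lambda)}-\sqrt{p_{01}}\,e^{-\xi/(2\Lambda)}\big)^2
  -\big(\sqrt{p_{10}}-\sqrt{p_{01}}\big)^2.
\end{align*}
Let $\xi\ge0$, the other case being symmetric. Then $p_0\ge1-\vr^L$, and
\begin{align*}
  S-\big(\sqrt{p_{10}}-\sqrt{p_{01}}\big)^2
  &\le8p_1\sinh^2\frac{\xi}{2\Lambda}\le\frac{8p_1}{\Lambda^2}\sinh^2\frac\xi2\\
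  &=\frac{2(p_1-\vr^L)^2}{\Lambda^2p_0\vr^L(1-\vr^L)}\le\frac{C}{\Lambda^2}(p_1-\vr^L)^2.
\end{align*}
We have $N^2\EE(\sqrt{p_{10}}-\sqrt{p_{01}})^2\le C\cE_j$, and Pinsker's inequality
gives $\EE(p_1-\vr^L)^2\le H_j-H_{j-1}$. Altogether,
\begin{equation}\label{2.local}
  \frac{dH_j}{dt}\le2\sum_{l<j}\cC_l+C\Lambda e_j+\frac{CN^2}{\Lambda}(H_j-H_{j-1}).
\end{equation}

Next, we bound $H_{2K}-H_0$, where $K$ is a multiple of an integer $\ell$. This is
the relative entropy of $(\zeta_1,\ldots,\zeta_{2K})$ given $\omega$. We split the
sites into blocks $B$ of length $\ell$, and the entropy into two parts. The first part
is the relative entropy of the numbers of ions in the blocks. By the standard lower
bound for binomial probabilities, it is at most
$\sum_B(\log(\ell+1)+C\ell\,\EE(\bar\zeta_B-\vr^L)^2)$. The second part is the
entropy of the positions inside the blocks, relative to the uniform law. The
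logarithmic Sobolev inequality on a finite connected graph and its tensorization
bound it by $C_\ell N^{-2}\sum_j\cE_j$. In view of \eqref{2.two} and \eqref{2.est},
\begin{equation}\label{2.cond}
  \int_s^t(H_{2K}-H_0)dt'\le CK\frac{\log(\ell+1)}\ell+\frac{CK^2}N+\frac{C_\ell}N.
\end{equation}

Finally, fix a large integer $P$, and then $\ell$ with $\log(\ell+1)/\ell\le4^{-P}$.
Let $K_0$ be the smallest multiple of $\ell$ above $4^{-P}N$. By \eqref{2.est}, one of
the numbers $K=2^pK_0$, $0\le p<P$, satisfies $\int\sum_{K<j\le2K}e_jdt'\le CN/P$.
For this $K$ and large $N$, the right-hand side of \eqref{2.cond} is at most
$CK^2/N$. We choose $\Lambda=K\sqrt P$, average \eqref{2.local} over $K<j\le2K$, and
integrate in time. Together with \eqref{2.growth}, this gives
$$
  (\gamma^2-C_0\delta)N\le CK+\frac{C\Lambda}{K}\,\frac NP
  +\frac{CN^2}{\Lambda K}\,\frac{K^2}N+o(N)\le C\big(2^{-P}+P^{-1/2}\big)N+o(N).
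$$
Since $C$ does not depend on $P$, this is a contradiction.
\end{proof}

{\em Step 5: Limit $N\to\infty$.} Suppose that \eqref{1.hydro} fails. Then, along a
subsequence and for some initial configurations, the event in \eqref{1.hydro} has
probability $e^{-o(N)}$. Let $\QQ_N$ be the conditioned laws. Events of exponentially
small $\PP$-probability have $\QQ_N$-probability $o(1)$. By \eqref{2.tight}, a
subsequence of $M^N$ converges in law under $\QQ_N$, in the uniform norm, to a
continuous random function $M$ with $\dist(M,\cS_T)\ge\eps$. We reach a
contradiction by showing that $M\in\cS_T$ almost surely.

Estimate \eqref{2.Z}, applied to a countable dense set of smooth functions $\phi$,
gives $\pa_tM\in L^2$. Property (S2) holds for $M^N$ at all levels in
$[a^N+1/N,b^N-1/N]$, since the ions keep their order, and it passes to uniform limits.
We apply Lemma \ref{lem.word} with rational parameters and use continuity. Almost
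surely,
$$
  \big|\Theta_i(y,t)-M_i(0,t)-(y-a(t))\theta_i^L\big|^2\le C_0(y-a(s'))
$$
whenever $s'<t$ and $a<y<b$ on $[s',t]$. Letting $s'\searrow s$ gives the first part
of (S3). The second part is its mirror image.

Let $\vr_\delta(x)=\delta^{-1}\int_x^{x+\delta}\vr\,dx'$. By \eqref{2.two} and
\eqref{2.est}, the limit satisfies
$$
  \EE\int_0^T\!\!\int_0^{1-2\delta}|\vr_\delta(x+\delta)-\vr_\delta(x)|^2dxdt\le C\delta^2,
  \qquad\EE\int_0^T|\vr_\delta(0)-\vr^L|^2dt\le C\delta,
$$
and similarly at $x=1$. By Fatou's lemma, $\vr\in L^2(0,T;H^1(0,1))$, and $\vr$ has the
required traces. For $0<j<N$, the drift of $\sum_iM_i^N(j/N,t)/D_i$ under $\PP$ equals
$$
  N(\zeta_{j+1}-\zeta_j)+\frac12\sum_{i=1}^n
  \big(\eta_j^i\eta_{j+1}^0+\eta_j^0\eta_{j+1}^i\big)\pa_xF_i(j/N)+O(1/N).
$$
We test with $N^{-1}\phi(j/N,t)$, where $\phi$ is smooth and compactly supported in
$(0,1)\times(0,T)$. The martingale part has jumps of size $O(N^{-2})$ and total jump
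rate $O(N^3)$. It therefore exceeds a fixed level only with exponentially small
$\PP$-probability. By Lemmas \ref{lem.est} and \ref{lem.block}, each of the two
products may be replaced by $\bar\eta_B^i(1-\vr_\delta^N(j/N))$, where $B$ is a block
of length $\ell$ at $j$. The mean error is at most $C(\ell^{-1/2}+\delta)+o(1)$. Since
$\phi(1-\vr_\delta^N)\pa_xF_i$ is equicontinuous in $x$, we may then replace
$\bar\eta_B^i$ by $u_i^N$. The resulting functional is continuous in $M^N$. We let
$N\to\infty$, $\ell\to\infty$, and $\delta\to0$ and obtain (S1). This proves
\eqref{1.hydro}.

\medskip
{\em Step 6: Compactness of the solution set.} The composition $\theta=\pa_y\Theta$
is a probability vector. Where the derivative does not exist, we set $\theta=\theta^L$.

\begin{lemma}\label{lem.struct}
Every weak solution satisfies $u=\theta(m,t)\vr$ and $\pa_tM=\theta(m,t)\pa_tm$ a.e.,
and
\begin{equation}\label{2.m}
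  r\pa_tm=\pa_x^2m+g,\qquad r=\sum_{i=1}^n\frac{\theta_i(m,t)}{D_i},\qquad
  g=\vr(1-\vr)\sum_{i=1}^n\theta_i(m,t)\pa_xF_i.
\end{equation}
For $s<t$, the interval $(a(t),b(t))$ splits into three consecutive, possibly empty
intervals, on which $\theta(\cdot,t)$ equals $\theta^L$, $\theta(\cdot,s)$, and
$\theta^R$, respectively. The middle one is $(\max_{[s,t]}a,\min_{[s,t]}b)$. The set
$\cS_T$ is compact.
\end{lemma}

\begin{proof}
For a.e.\ $t$, the function $\vr(\cdot,t)$ is continuous and positive at both ends.
Thus, the open set $\{a<m<b\}$ has full measure. By (S2), $M$ is locally on this set a
fixed Lipschitz function of $m$. The chain rule and (S1) give the first assertions.

If a level $y$ has entered from the left, then so has every level in $(a(t),y)$, by
the intermediate value theorem. The same holds on the right. With (S2) and (S3), this
gives the three intervals.

By \eqref{2.m}, the total concentration solves the uniformly parabolic equation
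\begin{equation}\label{2.rho}
  \pa_t\vr=\pa_x\big(r^{-1}(\pa_x\vr+g)\big),\qquad|g|\le C\vr(1-\vr).
\end{equation}
The energy estimate bounds $\pa_x\vr$, and hence $\pa_tM$, in $L^2$, uniformly on
$\cS_T$. As $|\pa_xM|\le1$, the set $\cS_T$ is equicontinuous.

Let $M^k\in\cS_T$ converge uniformly to $M$. By interpolation, $\vr^k\to\vr$ strongly
in $L^2$, so (S1) passes to the limit, and so does (S2). Let $y=a(s)$ be as in (S3),
and let $a(t)<y'<y$. For large $k$, we have $a^k(t)<y'<a^k(s)$ and $y'<b^k$ on
$[s,t]$. Hence, (S3) applies to $M^k$ at the level $y'$. We let $k\to\infty$ and
$y'\nearrow y$, and argue in the same way on the right.
\end{proof}

By compactness, solutions whose initial data are close enough to $u^0$ are close to
$\cS_T(u^0)$. Every $u^0$ is a weak limit of configurations. The remaining statements
of Theorem \ref{thm.hydro} now follow from \eqref{1.hydro} and a diagonal argument in
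$T$.

\section{Uniqueness of weak solutions}\label{sec.unique}

We prove Theorem \ref{thm.unique} in three steps. We use the weak maximum principle
for functions in $W_2^{2,1}$. In one space dimension, it holds for uniformly parabolic
operators with bounded measurable coefficients \cite[Theorem 7.1]{Lie96}.

\medskip
{\em Step 1: H\"older continuity and positivity.} Let $M$ be a weak solution and let
$t_*>0$. We apply the H\"older estimate up to the boundary
\cite[Chap.~III, Theorem 10.1]{LSU68} to \eqref{2.rho}. It bounds $\vr$ in
$C^{\alpha,\alpha/2}$ for $t\ge t_*/2$, with some $\alpha\in(0,1)$. In particular,
$\vr$ and $1-\vr$ are bounded from below near the ends. Both functions solve linear
equations $\pa_tv=\pa_x(r^{-1}\pa_xv+\chi v)$, where here and below $\chi$ denotes a
bounded function. Harnack's inequality \cite{ArSe67} yields
\begin{equation}\label{3.pos}
  c\le\vr\le1-c\quad\mbox{for }t\ge t_*.
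\end{equation}
The constants depend on $t_*$, but not on $M$ or $T$. Under (A4), the H\"older
estimate, and hence the lower bound for $\vr$, hold up to $t=0$.

The function $U=m-\vr^Lx-(\vr^R-\vr^L)x^2/2$ satisfies $\pa_xU=0$ at both ends. After
even and $2$-periodic extension of $U$, $r$, and $g$, it solves
\begin{equation}\label{3.U}
  r\pa_tU=\pa_x^2U+g+\vr^R-\vr^L\quad\mbox{for }x\in\R.
\end{equation}
We subtract from $U$ its tangent line at $(x_0,s)$ and compare with
$\pm C(l^{1+\alpha}+l^{\alpha-1}((x-x_0)^2+C'(t-s)))$, where $0<l\le1$. This shows that
\begin{equation}\label{3.hold}
  |m(x,t)-m(x,s)|\le Cl^{1+\alpha}\quad\mbox{for }t_*\le s\le t\le s+l^2.
\end{equation}
Under (A4), we may take $t_*=0$. At $s=0$, we may then use $\alpha=1$, so
$|m(x,t)-m(x,0)|\le Ct$.

\medskip
{\em Step 2: Bound for the flux.}

\begin{lemma}\label{lem.flux}
{\rm(i)} Under (A4), $\pa_tm$ is bounded on $(0,1)\times(0,T)$.

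{\rm(ii)} Let $t_1\ge1$, and let $M$ be a weak solution such that $\theta(\cdot,t)$ has
total variation at most $2$ for $t\ge t_1$. Then, for $x\in[0,1]$ and $t\ge t_1+1$, the
left time derivative $p(x,t)$ of $m$ exists, $|p|\le C$, and
$$
  |m(x,t-\tau)-m(x,t)+p(x,t)\tau|\le C\tau^{1+\alpha/4}\quad\mbox{for }0<\tau\le1,
$$
where $C$ does not depend on $M$ or $t_1$.
\end{lemma}

\begin{proof}
In both cases, $\theta(\cdot,t)$ has uniformly bounded variation; in case (i), this
follows from Lemma \ref{lem.struct}. Fix $(x_0,t_0)$, let $\nu$ be the variation measure
of $\theta(\cdot,t_0)$, and let $t_0-l^2\le t\le t_0$. By \eqref{3.hold}, $m$ changes by
at most $\delta=Cl^{1+\alpha}$ during this time. Since $\vr\ge c$, the level $m(x,t)$
stays inside the channel on $[t,t_0]$ unless $x$ is within $C\delta$ of an end. For all
other $x$, (S2) gives
$$
  |\theta(m(x,t),t)-\theta(m(x,t_0),t_0)|\le\nu\big([m(x,t_0)-\delta,m(x,t_0)+\delta]\big).
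$$
Thus, the integral of the left-hand side over $(0,1)$ is at most $Cl^{1+\alpha}$. The
functions $\vr$ and, by \eqref{2.Phi}, $\pa_xF_i$ change by at most $Cl^\alpha$.
Consequently, the mean value of
$$
  |r-r(\cdot,t_0)|^2+|g-g(\cdot,t_0)|^2
$$
over $(x_0-l,x_0+l)\times(t_0-l^2,t_0)$ is at most $Cl^\alpha$.

We apply Lemma \ref{lem.app} to \eqref{3.U} with the radius $l=l_0\min\{1,\sqrt{t_0}\}$.
By Step 1, $U$ differs from an affine function of $x$ by at most $Cl^2$ on this cylinder.
Both assertions follow.
\end{proof}

{\em Step 3: Comparison.} Let $M$, $\widetilde M\in\cS_T(u^0)$ agree up to time
$t_0\ge0$. We show that they agree on $[t_0,t_0+l^2]$ for small $l>0$. Set
$w=m-\widetilde m$, and let $\delta$ be the supremum of $|w|$ on this time interval.
Suppose that $\delta>0$. By Lemma \ref{lem.flux}, $\delta\le Cl^2$, and the functions
$$
  y_1(t)=\max_{[t_0,t]}a,\qquad y_2(t)=\min_{[t_0,t]}b
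$$
are Lipschitz continuous. They satisfy $y_1<y_2$ for small $l$, and
$|y_k-\widetilde y_k|\le\delta$. Let $\nu_t$ be the variation measure of
$\theta(\cdot,t_0)$ plus atoms of mass $2$ at $y_1(t)$ and $y_2(t)$. The description of
$\theta$ in Lemma \ref{lem.struct} shows that
$$
  |\theta(m,t)-\widetilde\theta(\widetilde m,t)|\le\nu_t([m-2\delta,m+2\delta])=:\omega(x,t).
$$
Since $\int_0^xu\,dx'=\int_a^m\theta\,dy$, it also shows that
$d(u,\widetilde u)\le C\delta$, and therefore
$|\pa_xF_i-\pa_x\widetilde F_i|\le C\delta$. We subtract the equations \eqref{2.m} and use
the bound for $\pa_t\widetilde m$. With $\mathcal L=r\pa_t-\pa_x^2-\chi\pa_x$, we find that
$$
  |\mathcal Lw|\le C(\omega+\delta),\qquad\pa_xw=0\ \mbox{ at }x=0,1,\qquad w(\cdot,t_0)=0.
$$

Let $\psi\in W^{2,\infty}(\R)$ be the even function with $\psi''(s)=-1$ for
$|s|<2\delta$, $\psi''(s)=2\delta/l$ for $2\delta<|s|<2\delta+l$, and $\psi=0$ elsewhere.
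Then $|\psi'|\le2\delta$ and $0\le\psi\le\delta(2\delta+l)$. Set
$$
  Z(x,t)=\int\psi(m(x,t)-y)\,\nu_t(dy).
$$
The functions $\mathcal Lm$, $y_1'$, and $y_2'$ are bounded. Hence,
$$
  \mathcal LZ\ge\vr^2\omega-C\delta/l,\qquad0\le Z\le C\delta l,\qquad|\pa_xZ|\le C\delta.
$$
We define
$$
  \overline w=C_1Z+C_2\delta l\big(e^{-x/l}+e^{-(1-x)/l}\big)+C_3\delta(t-t_0)/l
$$
and choose $C_1$, $C_2$, $C_3$ large, in this order and independently of $l$ and
$\delta$. Since $\vr\ge c$, we obtain $\mathcal L\overline w\ge|\mathcal Lw|$ and
$\pa_x\overline w(0,t)<0<\pa_x\overline w(1,t)$. The functions $\pm w-\overline w$ cannot
have a maximum at $x=0$ or $x=1$. By the maximum principle, $|w|\le\overline w$, that is,
$\delta\le C\delta l$. This is impossible for small $l$.

We conclude that $m=\widetilde m$. Then Lemma \ref{lem.struct} and (S2) give
$M=\widetilde M$, and Theorem \ref{thm.unique} is proved.

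\section{Large-time behavior}\label{sec.time}

Time shifts of weak solutions are again weak solutions, after subtracting a constant.
In this section, the constants do not depend on the solution or on time.

\subsection{Conducting states}

We prove Theorem \ref{thm.cond}(i). Let $M$ be stationary and set $\jmath=\sum_iJ_i$. If
$\jmath=0$, then $J=0$ by Lemma \ref{lem.struct}. By symmetry, it suffices to consider
$\jmath>0$. After a finite time, all levels in the channel have entered from the left, so
$u=\theta^L\vr$ and $J=\jmath\theta^L$. With $r^L=\sum_i\theta_i^L/D_i$ and
$\bar F=\sum_i\theta_i^LF_i$, the problem reduces to
\begin{equation}\label{4.stat}
  \vr'+\vr(1-\vr)\bar F'=-r^L\jmath,\qquad\vr(0)=\vr^L,\quad\vr(1)=\vr^R.
\end{equation}
Conversely, a solution to \eqref{4.stat} with $\jmath>0$ defines a stationary weak
solution.

Let first $\bar F'$ be a given continuous function, and extend $\vr(1-\vr)$ by zero
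outside $[0,1]$. For the initial-value problem, $\vr(1)$ is a decreasing bijection of
$\jmath\in\R$. Hence, \eqref{4.stat} has a unique solution $(\vr,\jmath)$. If
$\jmath\neq0$, the values $0$ and $1$ can be crossed in one direction only, and if
$\jmath=0$, they are equilibria. Thus, $0<\vr<1$. Integration gives
$r^L|\jmath|\le1+\sup|\bar F'|$, so $\vr$ is bounded in $C^1$. Schauder's theorem now
yields a solution to \eqref{4.stat} coupled with \eqref{1.poi}. Every solution satisfies
$$
  r^L\jmath\int_0^1\frac{dx}{\vr(1-\vr)}=-\big[\logit\vr+\bar F\big]_0^1=A^L.
$$
This proves the existence criterion. Uniqueness is a consequence of the next lemma.

\begin{lemma}\label{lem.contr}
Let two weak solutions have the composition $\theta^L$ on a time interval, and let $w$ be
the difference of their functions $m$. Then $\max_xw$ is nonincreasing, $\min_xw$ is
nondecreasing, and $\max_xw-\min_xw$ decreases at least by a fixed factor $1-c$ per unit
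time.
\end{lemma}

\begin{proof}
By \eqref{2.Phi} and \eqref{2.m}, $w$ solves the Neumann problem for
$$
  r^L\pa_tw=\pa_x^2w+\chi\pa_xw-\kappa\Big(w-\int_0^1w\,dx\Big),\qquad
  \kappa=\beta\lambda^{-2}(\bar z^L)^2\vr(1-\vr)\ge0.
$$
So do $v=w-\min w(\cdot,s)$ and $v=\max w(\cdot,s)-w$. Testing with the negative part of
$v$ and using Gronwall's lemma shows that $v\ge0$ for $t\ge s$. Then $v$ is a
supersolution of the equation without the integral term. After reflection, the lower
bound for the fundamental solution \cite{Aro68} gives
$v(\cdot,s+1)\ge c\int_0^1v(x,s)dx$. We add the two inequalities.
\end{proof}

\subsection{Stability and lifetimes}

We prove Theorem \ref{thm.cond}(ii) for the state $M^*$ with $\jmath>0$. The point is to
show that the backflow from the right reservoir stops. Set $t_1=1+2/\jmath$ and
$t_2=t_1+2$, and let $\eps'>0$ be small. The profile $u^*$ satisfies (A4). By Theorem
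\ref{thm.unique} and the compactness of $\cS_{t_2}$, all solutions starting sufficiently
close to $u^*$ satisfy $|M-M^*|\le\eps'$ up to time $t_2$.

In particular, $b(t_1)<0=a(0)$, so all initial levels have left the channel by time
$t_1$. By Lemma \ref{lem.struct}, Lemma \ref{lem.flux}(ii) applies. We fix a small $\tau$
there, and then take $\eps'$ small. It follows for $t\ge t_1+1$ that
\begin{equation}\label{4.back}
  |m-m^*|\le2\eps'\ \mbox{ on }[0,1]\times[t-1,t]\qquad\mbox{implies}\qquad
  p(1,t)\le-\jmath/2.
\end{equation}
Hence, $b$ decreases on $[t_2-1,t_2]$, and $b(t_2)=\min_{[0,t_2]}b<a(0)$. All levels
present at time $t_2$ have therefore entered from the left. As long as
$|m-m^*|\le2\eps'$, the function $b$ keeps decreasing by \eqref{4.back}, the composition
remains $\theta^L$, and Lemma \ref{lem.contr} gives $|m-m^*|\le\eps'$. By continuity,
this holds for all times. We conclude that
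\begin{equation}\label{4.stab}
  |M-M^*|\le3\eps',\qquad d(u(t),u^*)\le Ce^{-ct}\quad\mbox{for all }t\ge0.
\end{equation}

Let \eqref{4.stab} hold whenever $d(u(0),u^*)\le2\delta$, where $\delta\le\eps'$. Choose
$T\ge1$ with $Ce^{-cT}\le\delta/2$, and let $d(u^N(0),u^*)\le\delta$. By Theorem
\ref{thm.hydro}, $M^N$ is within $\delta/4$ of a weak solution on $[0,T]$, except with
probability $e^{-c'N}$. Then $|M^N-M^*|\le4\eps'$ on $[0,T]$ and $d(u^N(T),u^*)\le\delta$.
By the Markov property, we may repeat this $\lfloor e^{c'N/2}\rfloor$ times. Taking
$\eps'$ small compared to $\eps$ proves the claim.

\subsection{Blockade}

We prove Theorem \ref{thm.cond}(iii). The relevant free energy does not contain the
entropy of mixing of the species. Let $w_i=\logit\vr+F_i$, and let $w_i^D$ be the affine
function with the same boundary values. Its slope is $-A_i$, where
$A_i=\logit\vr^L-\logit\vr^R+\beta z_iV$. The functional
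$$
  \mathcal F=\int_0^1\bigg(\vr\log\vr+u_0\log u_0+\frac{\beta\lambda^2}2|\pa_x(\Phi-\Phi^D)|^2
  +\sum_{i=1}^nu_i\big(\beta z_i\Phi^D+W_i-w_i^D\big)\bigg)dx
$$
is bounded and has the variational derivatives $w_i-w_i^D$. For $t\ge1$, they are square
integrable in time with values in $H_0^1(0,1)$, by \eqref{3.pos}. Lemma \ref{lem.struct}
gives $\sum_i\theta_i\pa_xw_i=r\pa_tm/(\vr u_0)$, and therefore
\begin{equation}\label{4.energy}
  \frac{d\mathcal F}{dt}=-\sum_{i=1}^n\int_0^1\pa_x(w_i-w_i^D)\pa_tM_idx
  =-\int_0^1\frac{r(\pa_tm)^2}{\vr u_0}dx+\sum_{i=1}^nA_i\frac{dQ_i}{dt}.
\end{equation}

We claim that for every $t$ there exist $Q_+,Q_-\ge0$ such that
\begin{equation}\label{4.Q}
  |Q(t)-Q_+\theta^L+Q_-\theta^R|\le C.
\end{equation}
Let $t_0=1$. Define $t_{k+1}$ as the first time $t>t_k$, if any, at which
$\max_{[t_k,t]}a=\min_{[t_k,t]}b$, and let $y_k$ be the common value. These times do not
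accumulate, since $b-a\ge c$. By (S2) and continuity,
$\Theta(y_k,t_k)=\Theta(y_k,t_{k+1})$, and $|M(\cdot,t)-M(\cdot,t_k)|\le2$ between $t_k$
and $t_{k+1}$.

For $k\ge1$, the minimality of $t_k$ implies that $y_{k-1}=b(t_k)$ or $y_{k-1}=a(t_k)$.
In the first case, all levels present at time $t_k$ have entered from the left, and
$$
  \Theta(y_k,t_k)-\Theta(y_{k-1},t_k)=-(y_{k-1}-y_k)\theta^L,\qquad y_{k-1}-y_k\ge0.
$$
In the second case, this difference is a nonnegative multiple of $\theta^R$. Summing over
$k$ proves \eqref{4.Q}.

Since $\sum_iA_i\theta_i^{L,R}=A^{L,R}$, we infer from \eqref{4.energy} and \eqref{4.Q}
that
$$
  c\int_1^t\!\!\int_0^1|\pa_tM|^2dxds-A^LQ_++A^RQ_-\le C.
$$
This gives the assertions on weak solutions. In particular, $|Q(T)|\le C\sqrt T$. The
second moment of $Q^N(T)$ grows at most polynomially in $N$. Hence, \eqref{1.hydro}
shows that
$$
  \limsup_{N\to\infty}|J^N|=\limsup_{N\to\infty}T^{-1}|\EE_{\pi_N}Q^N(T)|\le CT^{-1/2}
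$$
for every $T$. Theorem \ref{thm.cond} is proved.

\subsection{Closed states}

We prove Theorem \ref{thm.closed} by pinning an interface between two species. In this
subsection, we allow an additive constant in $m$. Let $C_1$ be a bound for
$|\beta z_i\pa_x\Phi|$, and let $0<l<1/4$. We choose compact intervals $I_k$ and points
$x_\pm$ in $(1/2-l,1/2+l)$, ordered as $I_1<x_+<I_2<x_-<I_3$. Let $\phi_k\ge0$ be
continuous, supported in $I_k$, and of integral one. We set
$$
  W_1'=\Lambda(\phi_2-\phi_3),\qquad W_2'=\Lambda(\phi_1-\phi_2),\qquad W_i=0\quad(i>2).
$$
Define the barriers $m_\pm(x)=\int_{x_\pm}^x\vr_\pm dx'$ by
\begin{align*}
  &(\logit\vr_\pm)'=\pm(\Lambda\phi_2-C_1-1),\\
  &\logit\vr_+(0)=\logit\vr^L-1,\qquad\logit\vr_-(1)=\logit\vr^R-1.
\end{align*}
For large $\Lambda$, we have $\vr_+(1)>\vr^R$ and $\vr_-(0)>\vr^L$. Moreover,
$\vr_->\vr_+$ to the left of $I_2$ and $\vr_-<\vr_+$ to its right, so $m_-<m_+$. The
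functions $\vr_\pm$ have a positive lower bound independent of $l$ and $\Lambda$. We can
thus fix $l$ such that $m_+(0)<-4l$ and $m_-(1)>4l$.

We call a state {\em plugged} if $m_-\le m\le m_+$, the levels in $(-3l,0)$ are purely of
type $1$, and those in $(0,3l)$ are purely of type $2$. Plugged states form a compact set.
For large $N$, it contains lattice configurations with $m(0)\in N^{-1}\mathbb Z$.

Let a weak solution be plugged at $t=0$, and let $\eps\in(0,l)$ be small. We consider the
times $t\le1$ up to which $m_--\eps\le m\le m_++\eps$. The levels in $(-3l,3l)$ then stay
in the channel. Where $v=m-m_++\eps t$ is positive, we have $|m-m_+|\le\eps$. At such
points, the type is $1$ on $I_1$ and $2$ on $I_2\cup I_3$, so
$\sum_i\theta_i\pa_xF_i\le C_1-\Lambda\phi_2$. By \eqref{2.m},
$$
  r\pa_tv-\pa_x^2v-\chi\pa_xv\le r\eps-\vr_+(1-\vr_+)\le0\quad\mbox{on }\{v>0\}.
$$
Since $\pa_xv(0,t)>0>\pa_xv(1,t)$, the maximum principle gives $v\le0$. The lower barrier
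is treated in the same way. By continuity,
$$
  m_-+\eps t\le m\le m_+-\eps t\quad\mbox{for }0\le t\le1.
$$

By the compactness of $\cS_1$ and \eqref{1.hydro}, the chain started in any plugged
configuration satisfies these inequalities up to an error $\eps/2$, except with
probability $e^{-cN}$. On this event, no ion of the plug leaves the channel, and the
configuration is again plugged at time $1$. We iterate $\lfloor e^{cN/2}\rfloor$ times.
Since no ion can pass the plug, the theorem follows.

\subsection{The phase transition}

We prove Theorem \ref{thm.phase}. We claim that for every $\eps>0$ there exists $T$ such
that all weak solutions satisfy
\begin{equation}\label{4.unif}
  d(u(T),u^*)+|Q(T+1)-Q(T)-J^*|\le\eps.
\end{equation}
By compactness and time shifts, it suffices to show that a solution defined for all
$t\le1$ has the profile $u^*$ and the flux $J^*$.

Here, $g=0$. By \eqref{2.rho}, the $L^2$ norms of $(\vr-\vr^L)^+$ and $(\vr^R-\vr)^+$
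decay exponentially. As the solution exists for all negative times,
$\vr^R\le\vr\le\vr^L$. The function $Y=\sum_iM_i/D_i$ satisfies $\pa_tY=\pa_x\vr$, so
$$
  \frac d{dt}\int_0^1Ydx=\vr^R-\vr^L<0,\qquad
  \frac d{dt}\int_{1-\delta}^1Ydx=\vr^R-\vr(1-\delta,t)\le0.
$$
The first relation shows that $M$ is unbounded as $t\to-\infty$. By (S2), no level has
been in the channel forever. The second relation shows that $Y(1,\cdot)$ is
nonincreasing. If a level $y$, present at time $t$, had entered from the right at time
$s$, then (S2) and (S3) would give $M(1,t)-M(1,s)=(b(t)-y)\theta^R$. This would imply
that $Y(1,t)>Y(1,s)$, which is impossible.

Hence, all levels have entered from the left, $u=\theta^L\vr$, and
$r^L\pa_t\vr=\pa_x^2\vr$. A bounded solution to this Dirichlet problem that exists for all
negative times is affine. This proves \eqref{4.unif}. The theorem follows by applying
\eqref{1.hydro} on $[0,T+1]$ to the chain started from $\pi_N$. For the flux, we use again
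the polynomial bound on the second moment of $Q^N$.

\begin{appendix}
\section{A pointwise estimate for the time derivative}

The following estimate is a variant of known results for laminates; see Dong \cite{Don12}.
We prove it by Caffarelli's iteration \cite{Caf89}. Set $\Gamma_l=(-l,l)\times(-l^2,0]$.

\begin{lemma}\label{lem.app}
For $\alpha\in(0,1)$ and $\Lambda\ge1$, there exist $l_0\in(0,1)$ and $C>0$ with the
following property. Let $l\le l_0$, and let $U\in W_2^{2,1}(\Gamma_l)$ solve
$r\pa_tU=\pa_x^2U+g$. Let $r_0$, $g_0$ be functions of $x$ such that
$\Lambda^{-1}\le r,r_0\le\Lambda$, $|g_0|\le\Lambda$, and
$$
  \frac1{|\Gamma_s|}\int_{\Gamma_s}\big(|r-r_0|^2+|g-g_0|^2\big)dxdt\le\Lambda s^\alpha
  \quad\mbox{for }s\le l.
$$
Assume that $U$ differs from an affine function of $x$ by at most $Al^2$, where $A\ge1$.
Then there exists $p$ with $|p|\le CA$ such that
$$
  |U(0,-\tau)-U(0,0)+p\tau|\le CA\tau(\tau/l^2)^{\alpha/4}\quad\mbox{for }0<\tau<l^2.
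$$
\end{lemma}

\begin{proof}
We approximate by solutions to $r_0\pa_tP=\pa_x^2P$ of the form
$$
  P(x,t)=c_0+c_1x+p\bigg(t+\int_0^x\!\!\int_0^{x'}r_0\,dx''dx'\bigg).
$$
We claim that there exist $\sigma,\eps\in(0,1/2)$ with the following property. If
$|v|\le1$ in $\Gamma_1$, and if $r\pa_tv-\pa_x^2v$ and $r-r_0$ have $L^2(\Gamma_1)$ norms
at most $\eps$, then $|v-P|\le\sigma^{5/2}$ in $\Gamma_\sigma$ for some $P$ whose
coefficients are bounded by $C$.

Consider a sequence of such triples $(v,r,r_0)$ with $\eps\to0$. The interior $W_2^{2,1}$
estimate holds for measurable $r$ in one space dimension. Along a subsequence, $v$
therefore converges uniformly in $\Gamma_{3/4}$, and $r_0$ converges weakly* to some
$\bar r$. Since $r\pa_tv=(r-r_0)\pa_tv+\pa_t(r_0v)$, the limit solves
$\bar r(x)\pa_t\bar v=\pa_x^2\bar v$. All time derivatives of $\bar v$ solve the same
equation. By Caccioppoli's inequality, $\pa_t\bar v$ and $\pa_x\bar v$ are bounded and
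Lipschitz continuous in $\Gamma_{1/2}$, with universal constants. Taylor expansion gives
$|\bar v-\bar P|\le C\sigma^3$ in $\Gamma_\sigma$, where $\bar P$ is built from $\bar r$
and $p=\pa_t\bar v(0,0)$. The claim follows if $C\sigma^3\le\sigma^{5/2}/2$.

We subtract the affine function from $U$ and add the second primitive of $g_0$. After
enlarging $A$ by a fixed factor, we have $|U|\le Al^2$ and $r\pa_tU-\pa_x^2U=g-g_0$. Set
$l_k=\sigma^kl$. Starting from $P_0=0$, we construct $P_k$ such that
$$
  |U-P_k|\le A\sigma^{k\alpha/2}l_k^2\ \mbox{ in }\Gamma_{l_k},\qquad
  |p_{k+1}-p_k|\le CA\sigma^{k\alpha/2}.
$$
Indeed, given $P_k$, we have $|p_k|\le CA$ and
$(r\pa_t-\pa_x^2)(U-P_k)=g-g_0-p_k(r-r_0)$. Rescale
$(U-P_k)/(A\sigma^{k\alpha/2}l_k^2)$ to $\Gamma_1$. The right-hand side and $r-r_0$ then
have $L^2$ norms at most $Cl^{\alpha/2}$, which is less than $\eps$ for small $l_0$. The
claim provides $P_{k+1}$. The lemma follows with $p=\lim_kp_k$, by choosing $k$ such that
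$l_{k+1}^2\le\tau<l_k^2$.
\end{proof}
\end{appendix}

\end{document}
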